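\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\title{Computability of Quasiconvex Envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quasiconvex envelope $Qf$ of an energy density $f$ is the least average energy of a microstructure with a prescribed mean. We prove that an algorithm with access to $f$ can compute $Qf$ to any accuracy, for every continuous coercive $f$ of $p$-growth, $1<p<\infty$. This holds in all dimensions, although the quasiconvex hull of a computable set need not be computable. For multi-well energies we show that microstructures of frequency at most $N$ are optimal up to $C(\log N)^{-1/19}$, whatever the wells are. As an application, the $G$-closure of any finite family of linear conducting or elastic materials is computable.
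\end{abstract}

\maketitle

\section{Foreword}

We study computability, as Binder, Braverman, Rojas and Yampolsky \cite{BBRY} did in complex dynamics, for a basic problem of the calculus of variations. We first describe the problem and then state the results.

\subsection*{Numerical study of microstructure: the relaxation paradigm}
An elastic crystal minimizes an energy $\int f(\nabla u)$ in which $f$ typically has several wells. Minimizers often do not exist. Instead, minimizing sequences oscillate on finer and finer scales, and so does the real material \cite{BJ}. Since such a pattern cannot be resolved on a computer, one asks only for its average energy
$$Qf(A)=\inf_u\int_{\TT} f(A+\nabla u),\qquad \TT=\RR^d/\ZZ^d.$$
Here $A$ is a matrix and $u$ ranges over smooth periodic vector-valued maps. The function $Qf$ is the \emph{quasiconvex envelope} of $f$: its largest minorant which is quasiconvex in the sense of Morrey \cite{Mor}. See \cite{Dac} for the general theory.

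The same quantity governs composite materials. The \emph{$G$-closure problem} asks which effective tensors can be obtained by mixing given materials in given proportions. It has been solved explicitly in only a few cases \cite{Mil}.

\subsection*{The missing lower bounds, and the subject of this paper}
Every $u$ gives an upper bound for $Qf(A)$. Minimizing over growing finite-dimensional spaces gives a sequence which decreases to $Qf(A)$, but no rule for when to stop. Error estimates are known for particular wells whose optimal microstructure is understood in advance \cite{Lus,Chi}. Already for the four wells of the Tartar square, the energy decays more slowly than any power of the regularization length \cite{RT}.

In practice one computes the polyconvex envelope \cite{Bar}, which lies below $Qf$, or the rank-one convex envelope \cite{Dol}, which lies above it. In general neither equals $Qf$ \cite{Dac,Sv1}, and quasiconvexity cannot be expressed by a local condition \cite{Kr1}. The lack of a way to verify quasiconvexity is a long-standing difficulty, discussed for instance in \cite{Ball}. To our knowledge, no convergent scheme of certified lower bounds has been found, and it has remained open whether $Qf$ can be computed even in principle. We prove:

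\medskip\noindent
{\bf Theorem A.} {\it Let $1<p<\infty$. The quasiconvex envelope of a computable coercive function of $p$-growth is computable.}

\medskip\noindent
One algorithm works for all $f$, which it reads through an oracle. Gradients may be replaced by linearized strains, by divergence-free fields, or by the solutions of any homogeneous constant rank system with rational coefficients.

The last step of the proof uses an argument from \cite{BBRY}, where the Brolin-Lyubich measure of a rational map is computed without using any rate of convergence. That measure is the only \emph{balanced} one, failure to be balanced can be detected in finite time, and the space of measures is effectively compact. All wrong answers are therefore eventually eliminated (see also \cite{GHR}).

In our setting the natural measures are the distributions of oscillating fields, known as Young measures. Their classical characterization \cite{KP,FM} cannot serve as a test, because it refers to all quasiconvex functions. Our main step is to replace it by a balance condition whose failure can be detected. Roughly speaking, the condition says that the measure is built by superposing oscillations of bounded complexity. The number of superposed oscillations is unrestricted, and effective compactness allows us to ignore it.

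For multi-well energies that number can also be estimated. Let $Q_Nf$ be the infimum over trigonometric polynomials with frequencies at most $N$.

\medskip\noindent
{\bf Theorem B.} {\it Let $K$ be a non-empty compact set of matrices in the unit ball, and let $f=\dist^2(\cdot,K)$. For $|A|\le1$ and $N\ge2$,
$$0\le Q_Nf(A)-Qf(A)\le C(\log N)^{-1/19},$$
where $C$ does not depend on $K$.}

\medskip\noindent
For composites, Theorem A gives:

\medskip\noindent
{\bf Theorem C.} {\it The $G$-closure of finitely many non-degenerate linear conducting or elastic materials, mixed in prescribed proportions, is a compact set which is computable from the materials and the proportions.}

\medskip\noindent
In dynamics, the Brolin-Lyubich measure is computable even when the Julia set is not. The same contrast appears here: we give a computable set of wells whose quasiconvex hull, the zero set of $Qf$, is not computable.

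Our algorithms are far too slow for practical use, and we have not optimized the exponent in Theorem B. Energies of linear growth, and those taking the value $+\infty$, are not covered.

\section{Quasiconvexity}

\subsection{Constraints and envelopes}
Integrals without a specified measure are taken over $\TT$ with respect to Lebesgue measure. We write $\|\cdot\|$ for the $L^2$ norm and $e(t)=e^{2\pi it}$. The \emph{law} of a function on $\TT$ is the image of Lebesgue measure under it.

\begin{defn}
A \emph{constraint} is a smooth map $\Pi$ from $\RR^d\setminus\{0\}$ to the orthogonal projections of $\RR^m$ such that $\Pi(t\xi)=\Pi(\xi)$ for all real $t\ne0$, and such that $\Pi(k)$ is computable uniformly in $k\in\ZZ^d$. We set $\Pi(0)=0$.
\end{defn}

For gradients, $\RR^m$ is a space of matrices and $\Pi(\xi)$ projects onto the matrices $a\otimes\xi$. For a constant rank system, $\Pi(\xi)$ projects onto the kernel of the symbol. We prove Theorems A and B for an arbitrary fixed constraint. The letter $C$ denotes constants which depend only on $\Pi$.

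We also write $\Pi$ for the Fourier multiplier on $\TT$ with symbol $\Pi(k)$. It is an orthogonal projection of $L^2(\TT;\RR^m)$ which annihilates constants. By Calder\'on-Zygmund theory \cite{CZ,St}, it is of weak type $(1,1)$ and is bounded on $L^q$ for $1<q<\infty$, with
\begin{equation}\label{cz}
\|\Pi h\|_q\le C(q-1)^{-1}\|h\|_q\qquad(1<q\le2).
\end{equation}
Let $\Pi_N$ be the multiplier with symbol $\Pi(k)1_{|k|\le N}$. Let $\cV_N$ be its range on real fields, and let $\cV=\bigcup_N\cV_N$. Taking Fej\'er means shows that $\cV$ is dense in $\{v\in L^q:\Pi v=v\}$. Define
$$Q_Nf(A)=\inf_{v\in\cV_N}\int f(A+v),\qquad Qf=\inf_NQ_Nf,$$
and
$$\Delta g(A,v)=\int g(A+v)-g(A).$$
A continuous function $g$ is \emph{quasiconvex} if $\Delta g\ge0$ on $\RR^m\times\cV$.

\subsection{Localized plane waves}
A rapidly oscillating plane wave still nearly satisfies the constraint after it is cut off to a cube.

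\begin{lem}\label{wave}
Let $n,s\ge1$, and let $S\subset[0,1]^d$ be a coordinate cube of side $1/n$. Suppose that $\xi\in\RR^d$ and $a\in\mathbb C^m$ satisfy $ns\le|\xi|\le N/2$ and $\Pi(\xi)a=a$. Regard $z(x)=1_S(x)e(\xi\cdot x)a$ as a function on $\TT$. Then
$$\|z-\Pi_Nz\|^2\le Cs^{-1/2}\|z\|^2.$$
\end{lem}

\begin{proof}
We may assume $s\ge4d$, so that $\rho=n\sqrt s/(2\sqrt d)\ge1$. We have $\hat z(k)=a\prod_i\alpha_i(k_i)$, where
$$\sum_{k_i}|\alpha_i(k_i)|^2=\frac1n,\qquad|\alpha_i(k_i)|\le\frac1{|k_i-\xi_i|}.$$
Hence the frequencies with $\max_i|k_i-\xi_i|>\rho$ carry a fraction at most $Cn/\rho\le Cs^{-1/2}$ of $\|z\|^2$. Every other frequency satisfies $|k-\xi|\le|\xi|/(2\sqrt s)$. For these, $0<|k|\le N$ and $|\Pi(k)a-a|\le Cs^{-1/2}|a|$.
\end{proof}

\begin{lem}\label{glue}
Let $n,s,M$ be positive integers. Divide $\TT$ into $n^d$ equal cubes $S$, and choose $v_S\in\cV_M$ for each. There are a field $\tilde w$, whose normalized law on each $S$ is the law of $v_S$, and a field $w\in\cV_{2nsM}$, such that
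$$\|w-\tilde w\|\le Cs^{-1/4}\max_S\|v_S\|.$$
\end{lem}

\begin{proof}
Take independent uniform $\omega_S\in\TT$ and put
$$\tilde w(x)=\sum_S1_S(x)v_S(nsx+\omega_S)
=\sum_S\sum_{k\ne0}e(k\cdot\omega_S)\,1_S(x)e(nsk\cdot x)\hat v_S(k).$$
Each cube contains a whole number of periods, so $\tilde w$ has the required laws. Let $w=\Pi_{2nsM}\tilde w$. The random variables $e(k\cdot\omega_S)$ are orthonormal, so Lemma~\ref{wave} gives
$$\EE\|w-\tilde w\|^2\le Cs^{-1/2}\sum_S|S|\,\|v_S\|^2.$$
Some choice of the $\omega_S$ does at least as well as the average.
\end{proof}

In particular we recover a standard fact (compare \cite{FM}).

\begin{cor}\label{qc}
If $f$ is Lipschitz and bounded below, then $Qf$ is Lipschitz and quasiconvex.
\end{cor}

\begin{proof}
The function $Qf$ is finite and is an infimum of uniformly Lipschitz functions. Fix $A$ and $u\in\cV$. For each cube $S$ of side $1/n$, with center $x_S$, choose $v_S\in\cV$ which attains $Qf(A+u(x_S))$ to within $1/n$. Test $Qf(A)$ with $u+w$, where $w$ is given by Lemma~\ref{glue}. Letting $s\to\infty$ and then $n\to\infty$ yields $Qf(A)\le\int Qf(A+u)$.
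\end{proof}

\subsection{Approximation by Lipschitz energies}
We call a continuous function $f$ \emph{coercive of $p$-growth} if, for some $c\ge1$,
\begin{equation}\label{growth}
c^{-1}|B|^p-c\le f(B)\le c(1+|B|^p)\qquad(B\in\RR^m).
\end{equation}
For an integer $\ell\ge1$ put
$$f^\ell(B)=\min_{B'}\big(f(B')+\ell|B-B'|\big).$$
This function is $\ell$-Lipschitz, and $-c\le f^\ell\le f$. Approximation results like the next one are known for gradients \cite{Kr2}. The proof uses the truncation argument of Fonseca and M\"uller \cite{FM}.

\begin{prop}\label{lip}
If $f$ satisfies \eqref{growth} with $1<p<\infty$, then $Qf^\ell(A)\nearrow Qf(A)$ for every $A$.
\end{prop}

\begin{proof}
Let $t=\lim Qf^\ell(A)\le Qf(A)$. Choose $v_\ell\in\cV$ and measurable fields $b_\ell$ with
$$\int f(A+b_\ell)+\ell\|v_\ell-b_\ell\|_1\le t+1/\ell.$$
Then $(b_\ell)$ is bounded in $L^p$ and $\|v_\ell-b_\ell\|_1\to0$. Along a subsequence the laws of $b_\ell$ converge to a measure $\nu$ with finite $p$-th moment, and $\int f(A+B)\,d\nu(B)\le t$.

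Let $b'_\ell$ be the radial truncation of $b_\ell$ at a level tending to infinity. Then $\|b'_\ell-b_\ell\|_1\to0$, since $p>1$. If the levels grow slowly enough, then $\int|b'_\ell|^p\to\int|B|^pd\nu$, so the functions $|b_\ell'|^p$ are equi-integrable. The functions $|\Pi b'_\ell|^p$ are then equi-integrable too. To see this, split $b'_\ell$ into a uniformly bounded part and a part which is small in $L^p$, and use the boundedness of $\Pi$ on $L^{2p}$ and $L^p$.

By the weak type inequality,
$$\Pi b'_\ell-b'_\ell=\Pi(b'_\ell-v_\ell)+(v_\ell-b'_\ell)\longrightarrow0\quad\text{in measure}.$$
So the laws of $\Pi b'_\ell$ also converge to $\nu$. Using the density of $\cV$ and \eqref{growth}, we conclude that
$$Qf(A)\le\int f(A+\Pi b'_\ell)\longrightarrow\int f(A+B)\,d\nu(B)\le t.\qedhere$$
\end{proof}

\section{Computability}

\subsection{Points, functions and sets}
We recall the notions we need; details are in \cite{BBRY,Wei}. A \emph{computable metric space} is a metric space with a dense sequence whose mutual distances are uniformly computable. A \emph{ball} will have its center in this sequence and a rational radius. An \emph{oracle} for a point supplies approximations to it of any requested accuracy. An oracle for a continuous function on $\RR^m$ supplies, for each $n$, a rational polynomial which is within $2^{-n}$ of the function on $\{|B|\le n\}$.

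An open set is \emph{lower-computable} if it is the union of an algorithmically listed sequence of balls. Its complement is then called \emph{upper-computable}. Thus an algorithmically listed family of non-strict inequalities between computable functions defines an upper-computable set. A closed set is \emph{lower-computable} if the balls meeting it can be listed. This is the case if it has a uniformly computable dense sequence. A compact subset of a given ball in $\RR^m$ is \emph{computable} if it is both upper- and lower-computable. Equivalently, it can be approximated to any accuracy in the Hausdorff metric.

\subsection{Effective compactness}
A compact computable metric space $X$ is \emph{effectively compact} if a finite $2^{-n}$-net in $X$ can be computed from $n$. We use the following facts \cite{HR,GHR,BBRY}, which hold uniformly and relative to any oracle.

\begin{enumerate}
\item A countable product of uniformly effectively compact spaces is effectively compact.
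\item If $X$ is effectively compact, then so is the space $\cM(X)$ of Borel probability measures with the weak topology. For computable $g$, the map $\mu\mapsto\int g\,d\mu$ is computable.
\item If $X$ is effectively compact, there is an algorithm which, given an upper-computable set $Z\subset X$, halts if and only if $Z$ is empty.
\end{enumerate}

The last fact holds because a cover of $X$ by balls has a finite subcover, which can be certified on a fine enough net. Here is the argument of \cite{BBRY}, in the form we need.

\begin{lem}\label{unique}
Let $X$ be effectively compact and let $a<b$ be integers. Suppose that an upper-computable set $Z\subset[a,b]\times X$ projects onto a single point $t\in[a,b]$. Then $t$ is computable, uniformly from the description of $Z$.
\end{lem}

\begin{proof}
For each open rational interval $U$ of length $2^{-n}$, the set $Z\setminus(U\times X)$ is upper-computable. It is empty exactly when $t\in U$. Run the emptiness tests for all such $U$ in parallel, until one of them halts.
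\end{proof}

\section{Computability of the quasiconvex envelope}

\subsection{Separation of scales}
For $g\in C^3(\RR^m)$ and an integer $L\ge2$, set
$$[g]=\|D^2g\|_\infty+\|D^3g\|_\infty,\qquad N_L=2^{L^2+2}L^2.$$
The following proposition describes a field with arbitrarily many scales in terms of the fixed finite-dimensional space $\cV_{N_L}$.

\begin{prop}\label{scales}
There is an integer $C_0$, depending only on $\Pi$, with the following property. Let $h:\TT\to\RR^m$ be measurable with $|h|\le1$, and let $L\ge2$. Then there is a finite positive measure $\mu$ on $\RR^m\times\{v\in\cV_{N_L}:\|v\|\le C_0L^2\}$ such that $\int\|v\|^2d\mu\le1$ and
\begin{equation}\label{dynkin}
\Big|\int g(\Pi h)-g(0)-\int\Delta g\,d\mu\Big|\le C_0L^{-1/2}[g]
\end{equation}
whenever $[g]<\infty$.
\end{prop}

We first delete a sparse family of frequency bands carrying little energy. This is a familiar pigeonhole device, known as shifting in the theory of approximation algorithms \cite{HM}. We then freeze the coarse scales, as in the proof of G\aa rding's inequality. The errors at each scale are quadratic in the field, so their sum is bounded independently of the number of scales.

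\begin{proof}
\emph{Step 1: creating gaps.} Let $w=\Pi h$. Fix a smooth radial $\varphi\ge0$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_{i\ge0}\varphi(2^{-i}\xi)=1$ for $|\xi|\ge1$. Let $w^{(i)}$ have Fourier coefficients $\varphi(2^{-i}k)\hat w(k)$. It is the convolution of $h$ with an $L^1$-normalized dilate of a fixed Schwartz kernel, so
\begin{equation}\label{lp}
\|w^{(i)}\|_\infty\le C,\qquad\|\nabla w^{(i)}\|_\infty\le C2^i.
\end{equation}

Sort the indices $i\ge0$ into $L$ classes according to the residue of $\lfloor i/L\rfloor$ modulo $L$. The corresponding multipliers are non-negative and add up to $1$ on $\ZZ^d\setminus\{0\}$, so their squares add up to at most $1$. As $\|w\|\le1$, there is a class for which the sum of the $w^{(i)}$ has norm at most $L^{-1/2}$. Delete this class.

The remaining indices form intervals $I_1<I_2<\cdots$ with at most $L^2$ elements each. Consecutive intervals are separated by $L$ deleted indices. Put
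$$w_j=\sum_{i\in I_j}w^{(i)},\qquad u_j=\sum_{i<j}w_i,\qquad a_j=2^{\min I_j-1}.$$
The frequencies of $w_j$ satisfy
\begin{equation}\label{band}
a_j\le|k|\le2^{L^2+1}a_j,\qquad|k|\le2^{1-L}a_{j+1}.
\end{equation}
In particular the $w_j$ are orthogonal, and $\sum\|w_j\|^2\le1$. From \eqref{lp} we get
\begin{equation}\label{sup}
\|w_j\|_\infty\le CL^2,\qquad\|\nabla u_j\|_\infty\le C2^{-L}a_j.
\end{equation}
Since $a_{j+1}\ge2a_j$, the last inequality in \eqref{band} gives
\begin{equation}\label{grad}
\sum_j\frac{\|\nabla u_j\|^2}{a_j^2}
\le C4^{-L}\sum_i\|w_i\|^2\sum_{j>i}\frac{a_{i+1}^2}{a_j^2}\le C4^{-L}.
\end{equation}
Choose $J$ so large that $w'=w_1+\dots+w_J$ satisfies $\|w-w'\|\le2L^{-1/2}$.

\smallskip
\emph{Step 2: telescoping.} We may assume $[g]\le1$. Put
$$G(A,B)=g(A+B)-g(A)-Dg(A)\cdot B.$$
Taylor's formula gives
\begin{equation}\label{taylor}
\begin{aligned}
|G(A,B)-G(A',B)|&\le|A-A'|\,|B|^2,\\
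|G(A,B)-G(A,B')|&\le(|B|+|B'|)\,|B-B'|.
\end{aligned}
\end{equation}
For a field $v$ of mean zero, $\int G(A,v)=\Delta g(A,v)$. Hence $|\int g(w)-\int g(w')|\le4L^{-1/2}$. Next,
\begin{equation}\label{tele}
\int g(w')-g(0)=\sum_{j\le J}\int Dg(u_j)\cdot w_j+\sum_{j\le J}\int G(u_j,w_j).
\end{equation}
All frequencies of $w_j$ are at least $a_j$, so by Parseval's identity
$$\Big|\int Dg(u_j)\cdot w_j\Big|\le a_j^{-1}\|\nabla(Dg(u_j))\|\,\|w_j\|\le Ca_j^{-1}\|\nabla u_j\|\,\|w_j\|.$$
By \eqref{grad} and the Cauchy-Schwarz inequality, the first sum in \eqref{tele} is at most $C2^{-L}$ in absolute value.

\smallskip
\emph{Step 3: localization.} Let $r_j=L^2/a_j$. For $x\in\TT$ define
$$z_{j,x}(y)=w_j(x+r_jy)\quad(y\in[0,1)^d),\qquad v_{j,x}=\Pi_{N_L}z_{j,x}.$$
Then $\|v_{j,x}\|\le CL^2$ by \eqref{sup}, and
$$\int\|v_{j,x}\|^2dx\le\int\|z_{j,x}\|^2dx=\|w_j\|^2.$$
We have $z_{j,x}(y)=\sum_ke(k\cdot x)\,e(r_jk\cdot y)\hat w_j(k)$. For the frequencies which occur, $L^2\le|r_jk|\le N_L/2$ and $\Pi(r_jk)\hat w_j(k)=\hat w_j(k)$. Apply Parseval's identity in $x$, and then Lemma~\ref{wave} with $n=1$ and $s=L^2$. This gives
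$$\int\|z_{j,x}-v_{j,x}\|^2dx\le CL^{-1}\|w_j\|^2.$$

By translation invariance,
$$\int G(u_j,w_j)=\iint G\big(u_j(x+r_jy),z_{j,x}(y)\big)\,dy\,dx.$$
By \eqref{sup}, $|u_j(x+r_jy)-u_j(x)|\le CL^22^{-L}$. Use \eqref{taylor} to replace the two arguments of $G$ by $u_j(x)$ and $v_{j,x}(y)$. We obtain
$$\Big|\int G(u_j,w_j)-\int\Delta g(u_j(x),v_{j,x})\,dx\Big|\le C\big(L^22^{-L}+L^{-1/2}\big)\|w_j\|^2.$$
Let $\mu$ be the sum over $j\le J$ of the laws of $x\mapsto(u_j(x),v_{j,x})$. It does not depend on $g$, and $\int\|v\|^2d\mu\le1$. Adding up the errors proves \eqref{dynkin}.
\end{proof}

\subsection{Balanced measures}
The total mass of $\mu$ is the number of scales $J$, over which we have no control. We regain compactness by weighting each oscillation by its energy. Let $\hat\RR^m=\RR^m\cup\{\infty\}$ be the one-point compactification, and let
$$X_L=\hat\RR^m\times[0,C_0L^2]\times\{v\in\cV_{N_L}:\|v\|\le1\}.$$
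These spaces are effectively compact, uniformly in $L$. For $A\in\RR^m$ put
$$\cD g(A,r,v)=\int_0^1(1-\tau)\int D^2g(A+\tau rv)(v,v)\,d\tau.$$
For $r>0$ this equals $r^{-2}\Delta g(A,rv)$. If $g$ has compact support, then $\cD g$ extends continuously to $X_L$, with the value $0$ at $A=\infty$.

\begin{defn}
A measure $\nu\in\cM(\hat\RR^m)$ is \emph{balanced} if $\int|B|^2d\nu\le1$ and there are measures $\mu_L\in\cM(X_L)$, $L\ge2$, such that
\begin{equation}\label{bal}
\Big|\int g\,d\nu-g(0)-\int\cD g\,d\mu_L\Big|\le C_0L^{-1/2}[g]
\qquad\text{for all }g\in C^3_c(\RR^m).
\end{equation}
We call the sequence $(\mu_L)$ a \emph{witness} for $\nu$.
\end{defn}

The moment condition forces $\nu(\{\infty\})=0$. We need three properties of balanced measures.

\begin{lem}\label{exist}
If $|h|\le1$, then the law of $\Pi h$ is balanced.
\end{lem}

\begin{proof}
We have $\|\Pi h\|\le1$. Take $\mu$ from Proposition~\ref{scales}, and push $\|v\|^2\mu$ forward by the map $(A,v)\mapsto(A,\|v\|,v/\|v\|)$. The result has mass at most $1$. Place the missing mass at a point with $v=0$, where $\cD g$ vanishes. This defines $\mu_L$.
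\end{proof}

\begin{lem}\label{closed}
The pairs consisting of a balanced measure and a witness form an upper-computable subset of $\cM(\hat\RR^m)\times\prod_L\cM(X_L)$.
\end{lem}

\begin{proof}
The moment condition says that $\int\min(|B|^2,R)\,d\nu\le1$ for all integers $R\ge1$. It is enough to impose \eqref{bal} for the functions $P(B)(R^2-|B|^2)_+^4$, where $R$ is an integer and $P$ is a rational polynomial, since these approximate every $g\in C_c^3$ in the $C^3$ norm. For such $g$, the functions $g$ and $\cD g$ and the number $[g]$ are uniformly computable. So the set is defined by an algorithmically listed family of non-strict inequalities. The integer $C_0$ is part of the program.
\end{proof}

\begin{lem}\label{jensen}
If $\nu$ is balanced and $g$ is Lipschitz and quasiconvex, then $\int g\,d\nu\ge g(0)$.
\end{lem}

\begin{proof}
Mollification preserves quasiconvexity and approximates $g$ uniformly. We may therefore assume that $g$ is smooth, with bounded derivatives of orders $1$, $2$ and $3$. By quasiconvexity $\cD g\ge0$ for $r>0$, and by continuity also for $r=0$.

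Fix a smooth compactly supported $\chi$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For $R\ge1$ let $\chi_R(B)=\chi(B/R)$ and $g_R=\chi_Rg$. Since $g$ grows at most linearly,
$$[g_R]\le C_g,\qquad\|D^2g_R-\chi_RD^2g\|_\infty\le C_g/R.$$
On $X_L$ the fields $rv$ are uniformly bounded, because $\cV_{N_L}$ is finite-dimensional. Hence $\chi_R(A+\tau rv)=\chi_R(A)+O_L(1/R)$, and
$$\cD g_R(A,r,v)\ge\chi_R(A)\,\cD g(A,r,v)-C_{g,L}/R\ge-C_{g,L}/R.$$
Now \eqref{bal} gives
$$\int g_R\,d\nu\ge g(0)-C_{g,L}/R-C_0C_gL^{-1/2}.$$
Let $R\to\infty$, using dominated convergence, and then let $L\to\infty$.
\end{proof}

\subsection{Proof of Theorem A}
We prove the theorem in the following uniform version.

\begin{thm}\label{main}
For each constraint $\Pi$ there is an algorithm with the following property. Let $f$ be continuous and satisfy \eqref{growth} with $1<p<\infty$ and an integer $c$. Given $c$, a rational number $p_0\in(1,p]$, an integer $n$, and oracles for $f$ and $A\in\RR^m$, the algorithm outputs a rational number within $2^{-n}$ of $Qf(A)$.
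\end{thm}

\begin{proof}
Compute an integer $b>f(A)$. By \eqref{growth} and the inequality $|B|^{p_0}\le1+|B|^p$, we can compute $M$ such that
$$\int f(A+v)\le b+1\quad\Longrightarrow\quad\int|v|^{p_0}\le M.$$
Fix a rational $q$ with $1<q<\min(p_0,2)$. For such a field $v\in\cV$ and $\lambda\ge1$, put $h=\lambda^{-1}v\,1_{|v|\le\lambda}$. Then $|h|\le1$, and \eqref{cz} gives
$$\|v-\lambda\Pi h\|_1\le\|\Pi(v-\lambda h)\|_q\le C(q-1)^{-1}(M\lambda^{q-p_0})^{1/q}.$$
For each $\ell\ge1$, compute an integer $\lambda_\ell$ for which the right side is at most $1/(2\ell^2)$.

Consider the effectively compact space whose points consist of a number $t\in[-c,b]$ and of measures $\nu_\ell\in\cM(\hat\RR^m)$ and $\mu_{\ell,L}\in\cM(X_L)$, for $\ell\ge1$ and $L\ge2$. Let $Z$ be the subset defined by these conditions:
\begin{itemize}
\item[(a)] for each $\ell$, the measure $\nu_\ell$ is balanced, with witness $(\mu_{\ell,L})_L$;
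\item[(b)] for each $\ell$, $\int f^\ell(A+\lambda_\ell B)\,d\nu_\ell(B)\le t+1/\ell$;
\item[(c)] $t\le\int f(A+\Pi u)$ for every real trigonometric polynomial $u$ with rational coefficients.
\end{itemize}

\emph{The set $Z$ is upper-computable from the oracles.} For (a) this is Lemma~\ref{closed}, and for (c) it is immediate. The functions $f^\ell$ are computable from $f$: since $f\ge-c$, the minimum defining $f^\ell(B)$ is attained within distance $f(B)+c$ of $B$. Let $\chi_R$ be computable cutoffs as in Lemma~\ref{jensen}. Given (a), condition (b) is equivalent to the inequalities
$$\int\chi_R(B)\big(f^\ell(A+\lambda_\ell B)+c\big)\,d\nu_\ell(B)\le t+c+1/\ell,\qquad R=1,2,\dots,$$
and both sides of these are computable.

\emph{The set $Z$ contains a point with $t=Qf(A)$.} Condition (c) holds for this $t$. For each $\ell$, choose $v\in\cV$ with $\int f(A+v)\le t+1/(2\ell)$, and form $h$ as above with $\lambda=\lambda_\ell$. Let $\nu_\ell$ be the law of $\Pi h$, which is balanced by Lemma~\ref{exist}. Since $f^\ell$ is $\ell$-Lipschitz and $f^\ell\le f$,
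$$\int f^\ell(A+\lambda_\ell\Pi h)\le\int f(A+v)+\frac{\ell}{2\ell^2}\le t+\frac1\ell.$$

\emph{No other value of $t$ occurs in $Z$.} By (c) and density, $t\le Qf(A)$. By Corollary~\ref{qc}, the function $B\mapsto Qf^\ell(A+\lambda_\ell B)$ is Lipschitz and quasiconvex. Hence Lemma~\ref{jensen}, the inequality $Qf^\ell\le f^\ell$ and (b) give
$$Qf^\ell(A)\le\int Qf^\ell(A+\lambda_\ell B)\,d\nu_\ell(B)\le t+1/\ell.$$
By Proposition~\ref{lip}, $Qf(A)\le t$.

Lemma~\ref{unique} now computes $Qf(A)$.
\end{proof}

\subsection{Proof of Theorem B}
Let $f=\dist^2(\cdot,K)$. Take $\sigma\le1/2$ with $1/\sigma$ an integer, and set
$$L=\sigma^{-6},\qquad J=\sigma^{-7},\qquad f_0=f,\qquad f_{i+1}=Q_{N_L}f_i.$$
The function $f(A)-|A|^2=\min_{B\in K}(|B|^2-2A\cdot B)$ is $2$-Lipschitz. Since $\int|A+v|^2=|A|^2+\|v\|^2$, the same holds for each $f_i(A)-|A|^2$. Comparing with $v=0$, we see that for every $M$ the infimum defining $Q_Mf_i(A)$ is attained at a field with $\|v\|\le2$.

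The convex function $\dist^2(\cdot,\operatorname{conv}K)$ lies below every $f_i$. It is at least $f-1$, because a probability measure on $K$ has variance at most $1$. Therefore $0\le f-f_J\le1$.

\smallskip
\emph{Step 1: $f_J\le Qf+C\sigma$.} Let $g_0=J^{-1}(f_0+\dots+f_{J-1})$. Then $f_J\le g_0\le f$, and for $v\in\cV_{N_L}$
$$\Delta g_0(A,v)\ge\frac1J\sum_{i<J}\big(f_{i+1}(A)-f_i(A)\big)\ge-\sigma^7.$$
Mollify $g_0$ with an even kernel at scale $\sigma$, and subtract the constant which this adds to $|A|^2$. We obtain a function $g$ with
$$|g-g_0|\le2\sigma,\qquad[g]\le C\sigma^{-2},\qquad\Delta g\ge-\sigma^7\ \text{ on }\RR^m\times\cV_{N_L}.$$
We claim that the last bound implies
\begin{equation}\label{rel}
\Delta g(A,v)\ge-C\sigma\|v\|^2\qquad(v\in\cV_{N_L}).
\end{equation}

Let $v\ne0$ and $n=\lceil\sigma^6/\|v\|^2\rceil$. The sum of $n$ independent uniform translates of $v$ belongs to $\cV_{N_L}$. Its value at any point is distributed as $Y_n$, where $Y_i$ is the sum of $i$ independent vectors, each with the law of $v$. We telescope, as in Lindeberg's proof of the central limit theorem, and apply \eqref{taylor}:
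$$-\sigma^7\le\EE g(A+Y_n)-g(A)=\sum_{i<n}\EE\,\Delta g(A+Y_i,v)
\le n\Delta g(A,v)+[g]\,\|v\|^2\sum_{i<n}\EE|Y_i|.$$
For $i<n$ we have $\EE|Y_i|\le\sqrt{n-1}\,\|v\|\le\sigma^3$. Also $1/n\le\sigma^{-6}\|v\|^2$. Dividing by $n$ proves \eqref{rel}.

Now take any $v\in\cV$, and let $h(x)$ be a measurably chosen point of $K$ nearest to $A+v(x)$. Since $\Pi h$ is the orthogonal projection of $h-A$ to the range of $\Pi$,
$$\int f(A+v)=\|A+v-h\|^2\ge\|A+\Pi h-h\|^2\ge\int f(A+\Pi h)\ge\int g(A+\Pi h)-2\sigma.$$
Apply Proposition~\ref{scales} to $g(A+\cdot)$. By \eqref{rel} and the bound $L^{-1/2}[g]\le C\sigma$, the right side is at least $g(A)-C\sigma\ge f_J(A)-C\sigma$. This completes Step 1.

\smallskip
\emph{Step 2: realizing $f_J$ by a single field.} Put
$$n=N_L^{d+1}\sigma^{-8},\qquad s=\sigma^{-32},\qquad M_i=(2ns)^i,\qquad F_i=\sqrt{Q_{M_i}f}.$$
Each $F_i$ is $1$-Lipschitz, being an infimum of the functions $A\mapsto\|\dist(A+v,K)\|$. We show by induction that $F_i\le\sqrt{f_i}+Ci\sigma^8$, with $C$ independent of $i$. The case $i=0$ is clear.

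Given $A$, choose $u\in\cV_{N_L}$ with $\|u\|\le2$ and $\int f_i(A+u)=f_{i+1}(A)$. On each cube $S$ of side $1/n$, let $\bar u$ equal the value of $u$ at the center $x_S$. Since $\|\nabla u\|_\infty\le CN_L^{d+1}$, we have $|u-\bar u|\le C\sigma^8$. Choose $v_S\in\cV_{M_i}$ attaining $Q_{M_i}f(A+u(x_S))$, with $\|v_S\|\le2$. Lemma~\ref{glue} gives $\tilde w$ and $w$ with $u+w\in\cV_{M_{i+1}}$ and $\|w-\tilde w\|\le C\sigma^8$. Thus
\begin{align*}
F_{i+1}(A)&\le\|\dist(A+\bar u+\tilde w,K)\|+C\sigma^8\\
&=\|F_i(A+\bar u)\|+C\sigma^8\le\|F_i(A+u)\|+C\sigma^8.
\end{align*}
Since $\|\sqrt{f_i(A+u)}\|=\sqrt{f_{i+1}(A)}$, the induction step follows.

For $|A|\le1$ we have $f_J(A)\le4$. Taking $i=J$ and using Step 1,
$$Q_{M_J}f(A)\le f_J(A)+C\sigma\le Qf(A)+C\sigma.$$
Finally, $\log M_J\le CJL^2=C\sigma^{-19}$. As $Q_Nf(A)$ is non-increasing in $N$ and at most $4$, the theorem follows.\qed

\subsection{A counter-example}
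The \emph{quasiconvex hull} $K^{qc}$ of a compact set $K$ is the zero set of $Q(\dist^2(\cdot,K))$. It consists of the mean deformations which a crystal with wells $K$ can undergo at no cost. By Theorem A it is upper-computable whenever $K$ is computable. This cannot be improved.

\begin{prop}
For gradients in $\RR^{2\times2}$, there is a computable compact set $K$ such that $K^{qc}$ is not computable.
\end{prop}

\begin{proof}
Let $\varepsilon_n=2^{-n-2-j}$ if the $n$-th Turing machine halts at step $j\ge1$, and let $\varepsilon_n=0$ if it never halts. These numbers are uniformly computable. Put
$$P_n=\diag(2^{-n},2^{-n}),\qquad P_n'=P_n+\diag(2^{-n-2},\varepsilon_n).$$
The set $K=\{0\}\cup\{P_n,P_n':n\ge1\}$ is compact and computable. For distinct $B,B'\in K$ we have $\det(B-B')\ge0$. Equality holds only for the pairs $\{P_n,P_n'\}$ with $\varepsilon_n=0$.

We use the classical determinant argument (see \cite{Sv2}). If $A\in K^{qc}$, there are $v_i\in\cV$ and $K$-valued fields $h_i$ with $\|A+v_i-h_i\|\to0$. Recall that $\int\det(A+v_i)=\det A$. Hence a limit $\nu$ of the laws of $h_i$ has mean $A$ and satisfies $\int\det\,d\nu=\det A$. As the determinant is a quadratic form,
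$$\iint\det(B-B')\,d\nu(B)\,d\nu(B')=0.$$
So $\nu$ is supported on one point or on one exceptional pair. Thus $K^{qc}$ lies in the union of $K$ and the segments $[P_n,P'_n]$ with $\varepsilon_n=0$.

Conversely, if $\varepsilon_n=0$, then $P_n+\diag(2^{-n-3},0)\in K^{qc}$, as one sees by alternating $P_n$ and $P'_n$ in equal layers normal to the first axis. Therefore the ball of radius $2^{-n-4}$ about this matrix meets $K^{qc}$ if and only if the $n$-th machine never halts. If $K^{qc}$ were lower-computable, we could list the machines which never halt, and this is impossible.
\end{proof}

\section{The $G$-closure}

\subsection{Effective tensors}
Fix a constraint $\Pi$ and a number of phases $r$. Gradients of scalar functions correspond to conductivity, and symmetrized gradients to linear elasticity. The \emph{phases} are symmetric $m\times m$ matrices $\Lambda_1,\dots,\Lambda_r$ with eigenvalues in $[1/c,c]$, where $c$ is a given integer. A \emph{composite with fractions} $\theta=(\theta_1,\dots,\theta_r)$ is a measurable map $\iota:\TT\to\{1,\dots,r\}$ with law $\theta$. We write $\Lambda(x)=\Lambda_{\iota(x)}$.

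Let $\Pi$ act on matrix fields column by column. The map
\begin{equation}\label{neumann}
V\longmapsto\Pi\big((I-\Lambda/c)(I+V)\big)
\end{equation}
contracts $L^2$ by the factor $1-c^{-2}$. Its fixed point $V_\Lambda$ is the unique solution of the cell problem
$$\Pi V=V,\qquad\Pi(\Lambda(I+V))=0.$$
The \emph{effective tensor} is $\Lambda^*=\int\Lambda(I+V_\Lambda)$. It is symmetric, and
\begin{equation}\label{var}
a\cdot\Lambda^*a=\min_{v=\Pi v}\int(a+v)\cdot\Lambda(a+v)\qquad(a\in\RR^m),
\end{equation}
with the minimum at $v=V_\Lambda a$. In particular $\|I+V_\Lambda\|^2\le mc^2$. The \emph{$G$-closure} $G_\theta$ is the closure of the set of effective tensors of all composites with fractions $\theta$. See \cite{Mil} for background.

We need a standard consequence of Meyers' higher integrability argument \cite{Mey}.

\begin{lem}\label{meyers}
The map $\iota\mapsto\Lambda^*$ is uniformly continuous with respect to convergence in measure.
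\end{lem}

\begin{proof}
By interpolation, the norm of $\Pi$ on $L^q$ is at most $1+o(1)$ as $q\searrow2$. So \eqref{neumann} contracts $L^q$ for some $q>2$, and $\|I+V_\Lambda\|_q$ is bounded independently of the composite. Suppose two composites differ on a set of measure $\delta$. Use the minimizer for each as a competitor in \eqref{var} for the other. By H\"older's inequality, the effective tensors differ by $O(\delta^{1-2/q})$.
\end{proof}

\subsection{Proof of Theorem C}
All computations below use oracles for the $\Lambda_i$ and for $\theta$. The set $G_\theta$ lies in a known ball, so it is enough to show that it is lower- and upper-computable.

\smallskip
\emph{Lower computability.} Divide $\TT$ into $n^d$ equal cubes and order them in any way. Fill them in this order with the phases $1,\dots,r$, using volume $\theta_i$ of phase $i$, and sweeping each cube in the direction of the first axis. As $n$ and the ordering vary, we obtain a sequence of composites which is dense in measure among all composites with fractions $\theta$. Their effective tensors are uniformly computable, by iterating the contraction \eqref{neumann} in $L^2$. By Lemma~\ref{meyers} they are dense in $G_\theta$.

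\smallskip
\emph{Upper computability.} We use the familiar reformulation of the cell problem as a differential inclusion. On $\RR^{m\times m}\times\RR^{m\times m}\times\RR^r$ consider the constraint
$$\tilde\Pi(\xi)(V,W,y)=\big(\Pi(\xi)V,\ W-\Pi(\xi)W,\ y\big)\qquad(\xi\ne0),$$
and let $\tilde Q$ be the associated envelope. Let $e_1,\dots,e_r$ be the standard basis of $\RR^r$, and put
$$K=\bigcup_i\{(E,\Lambda_iE,e_i):E\in\RR^{m\times m}\},\qquad f_n(B)=\dist^2(B,K)+\frac{|B|^2}{n}.$$
The functions $f_n$ are uniformly computable and satisfy \eqref{growth} with $p=2$ and known constants. By Theorem~\ref{main}, the functions $\tilde Qf_n$ are uniformly computable, and in particular continuous. Set $b=mc^2(1+c^2)+1$. It remains to prove that
\begin{equation}\label{test}
D\in G_\theta\quad\Longleftrightarrow\quad\tilde Qf_n(I,D,\theta)\le b/n\ \text{ for all }n\ge1.
\end{equation}

For a composite with fractions $\theta$, the field $(I+V_\Lambda,\ \Lambda(I+V_\Lambda),\ e_\iota)$ takes values in $K$. Its mean is $(I,\Lambda^*,\theta)$, its oscillating part is fixed by $\tilde\Pi$, and its squared norm is at most $b$. This gives the right side of \eqref{test} for $D=\Lambda^*$, and by continuity for every $D\in G_\theta$.

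Conversely, assume the right side and let $\eta>0$. There is then a test field $(V,W,y)$ for $\tilde\Pi$ such that $(I+V,\,D+W,\,\theta+y)$ is within $\eta$ in $L^2$ of a $K$-valued field $(E,\Lambda E,e_\iota)$. Here $\Pi V=V$ and $\Pi W=0$, and $W$ and $y$ have mean zero. The composite $\iota$ therefore has fractions within $\eta$ of $\theta$. The residual
$$R=\Lambda(I+V)-D-W$$
satisfies $\|R\|\le(1+c)\eta$.

Put $U=V-V_\Lambda$. Since $\Pi U=U$, the field $U$ is orthogonal to $D$, to $W$, and to $\Lambda(I+V_\Lambda)$. Hence
$$c^{-1}\|U\|^2\le\int\Lambda U\cdot U=\int R\cdot U,$$
so that $\|U\|\le c\|R\|$. It follows that
$$|\Lambda^*-D|=\Big|\int(R-\Lambda U)\Big|\le(1+c^2)(1+c)\eta.$$
Changing $\iota$ on a set of measure at most $r\eta$ makes its fractions exactly $\theta$. By Lemma~\ref{meyers}, this changes $\Lambda^*$ by an amount which tends to $0$ with $\eta$. Thus $D\in G_\theta$. This proves \eqref{test} and Theorem C.\qed

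\end{document}
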